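\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cR{\mathcal{R}}
\newcommand\jb[1]{\langle #1\rangle}

\begin{document}

\title[Vlasov--Benney equation with white noise dispersion]
{Well-posedness of the Vlasov--Benney equation with white noise dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that arbitrarily weak white noise dispersion makes the
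Vlasov--Benney equation locally well posed in Sobolev spaces, in any
dimension and for all initial data. We also justify, with second order
rates, the quasineutral limit for ions and the semiclassical limit of the
cubic Schr\"odinger equation for mixed states, focusing or defocusing.
Without noise all three statements require a Penrose stability condition.
\end{abstract}

\keywords{Vlasov--Benney equation, regularization by noise,
quasineutral limit, semiclassical limit}
\subjclass[2020]{60H15, 60H50, 35Q83}

\maketitle

\section{Introduction}

Throughout the article a probability space $(\Omega,\cF,P)$ is fixed. It
carries a filtration $\{\cF_t\}$ satisfying the usual conditions and
independent standard Wiener processes $W^1,\dots,W^{d_1}$ relative to this
filtration. Positions $x$ range over a space $X$, which is either
$\bT^d=(\bR/2\pi\bZ)^d$ or $\bR^d$, $d\ge1$. Velocities $v$ range over
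$\bR^d$. We write $D=-i\nabla$.

By a {\em symbol\/} we mean a real even Borel function $V$ on $\bR^d$ with
$|V|\le1$. For a function $f(x,v)$ put
$$
\rho_f(x)=\int_{\bR^d}f(x,v)\,dv,\qquad \phi_f=V(D_x)\rho_f .
$$
For $\hbar\in(0,1]$ introduce the operator
$$
\Theta_\hbar(\phi)=\frac i\hbar\big[\phi(x+\hbar D_v/2)
-\phi(x-\hbar D_v/2)\big],
$$
and let $\Theta_0(\phi)=\nabla\phi\cdot\nabla_v$ be its limit as
$\hbar\to0$. Given real $d\times d$ matrices $A_1,\dots,A_{d_1}$, we
consider the Stratonovich equation
\begin{equation}\label{eq}
df_t+v\cdot\nabla_xf_t\,dt+\sum_{j}(A_jv)\cdot\nabla_xf_t\circ dW^j_t
=\Theta_\hbar(\phi_{f_t})f_t\,dt .
\end{equation}
The example to keep in mind is $d_1=1$, $A_1=\nu I$ with a small $\nu>0$.
Then free streaming is multiplied by $1+\nu\dot W$.

For $\hbar=0$ and $V\equiv1$, \eqref{eq} is the Vlasov--Benney equation with
noise. For $\hbar=0$ and $V(k)=(1+\varepsilon^2|k|^2)^{-1}$ it is the
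Vlasov--Poisson system for ions with linearized electrons and Debye length
$\varepsilon$, and $\varepsilon\to0$ is the quasineutral limit. For
$\hbar>0$ and symmetric $A_j$ it is the equation for the Wigner transform of
an operator $\gamma_t$ satisfying
$$
i\hbar\,d\gamma_t=\big[-\tfrac{\hbar^2}2\Delta+V(D)\rho_t,\gamma_t\big]dt
-\tfrac{\hbar^2}2\sum_j\big[\operatorname{div}(A_j\nabla),\gamma_t\big]
\circ dW^j_t,
$$
where $\rho_t(x)=\gamma_t(x,x)$. If $V\equiv\pm1$, this is the cubic
Schr\"odinger equation for mixed states with white noise dispersion.

Our aim is to show that, if the matrices $A_j^*$ have no common null vector,
then \eqref{eq} is locally well posed in Sobolev spaces, uniformly in $\hbar$
and $V$, whatever the shape of the initial velocity profiles and however small
the $A_j$. The quasineutral and semiclassical limits follow.

This is false when there is no noise. The force $-\nabla\rho_f$ is one
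derivative rougher than $f$, and near a profile with a two-stream instability
the frequency $k$ grows at a rate proportional to $|k|$. The equation is
solvable for analytic data \cite{JN}, but it is ill posed in Sobolev spaces,
as shown by Bardos and Nouri \cite{BN}, Han-Kwan and Nguyen \cite{HN}, and
Baradat \cite{Ba}. The same instabilities destroy the quasineutral limit
\cite{HH}. Accordingly, the Sobolev theory is restricted to stable data.
Bardos and Besse \cite{BB} treat profiles with one bump for $d=1$. The works
closest to ours are those of Han-Kwan and Rousset. In \cite{HR16} they prove
well-posedness and the quasineutral limit under the Penrose condition. In
\cite{HR25} they prove the semiclassical limit under a quantum Penrose
condition, and they describe the optimal stability condition for
well-posedness, found jointly with Carrapatoso. Chaub \cite{Ch} needs no
stability condition, but his interactions are less singular than $V\equiv1$.

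Since the work of Flandoli, Gubinelli, and Priola \cite{FGP} on the transport
equation it has been a basic question which ill-posed equations become well
posed under a conservative noise. White noise dispersion was studied for the
Schr\"odinger equation by de Bouard and Debussche \cite{BD}, and more general
modulations by Chouk and Gubinelli \cite{CG}. A recent example for a linear
weakly hyperbolic operator is given in \cite{BL}. We know of no earlier result
in which noise removes the Penrose condition for a singular Vlasov equation.
Apart from this, our assumptions on the data are weaker than those in
\cite{HR16} and \cite{HR25}, and our uniform bounds involve no loss of
derivatives.

The reason behind the result is the following. In the energy identity the
dangerous term is a product of two velocity averages with one extra
derivative. Each average gains half a derivative, with or without noise, so
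everything depends on the constant in this gain. Lions, Perthame, and
Souganidis \cite{LPS} found for the free stochastic transport equation that
the constant scales in time differently from the deterministic one. Indeed,
let $\eta$ be the variable dual to $v$. Without noise $\eta$ may spend time of
order $1/|k|$ in the unit ball, even during a very short interval $[0,t]$.
With noise this time is of order $\sqrt t/(\nu|k|)$.

We need such a bound in the presence of the force, whose term cannot be
treated as a source in $L_2$. We obtain it from a Fourier multiplier that
stays between $1$ and $2$ and has a steep concave corner at $\eta=0$. As in
Tanaka's formula, the It\^o correction at the corner is a local time. It
controls the gain of half a derivative with as large a coefficient as we wish.

Several ingredients are borrowed. We remove the stochastic terms by a random
change of variables, a device of Wentzell \cite{We}; see Krylov \cite{Kr} for
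its use with distribution-valued solutions of degenerate equations. Bounded
multipliers that produce smoothing go back to Doi \cite{Do} for Schr\"odinger
equations, and they were applied to deterministic velocity averaging in
\cite{JLT} and \cite{AL}. There the gain comes from a first order commutator
rather than from a second derivative. The operators $p,q$ below are taken from
\cite{HR25}. Slowly growing weights are used as in \cite{KT}, and comparing
approximations pairwise up to stopping times is in the spirit of \cite{GZ}.

We use the notation $\jb\xi=(1+|\xi|^2)^{1/2}$. The Fourier transform in
$(x,v)$ is $\hat f(k,\eta)$, and
$$
\Lambda=\Lambda(k,\eta)=(1+|k|^2+|\eta|^2)^{1/2}.
$$
On the torus, integrals in $k$ are sums. The measures $dk$, $d\eta$ are
normalized so that no constants appear in Plancherel's identity and in
convolutions. Then
\begin{equation}\label{kernel}
\widehat{\Theta_\hbar(\phi)g}(k,\eta)
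=-\int\kappa_\hbar(\ell\cdot\eta)\,\hat\phi(\ell)\,
\hat g(k-\ell,\eta)\,d\ell,
\end{equation}
where $\kappa_\hbar(z)=(2/\hbar)\sin(\hbar z/2)$ and $\kappa_0(z)=z$.

The results are stated in Section \ref{s2}. Section \ref{s3} contains
deterministic bounds for the density and the force. The multiplier is
introduced in Section \ref{s4} and applied in Section \ref{s5}. The theorems
are proved in Sections \ref{s6} and \ref{s7}.

\section{Main results}\label{s2}

\begin{assumption}\label{as}
There is a $\nu>0$ such that $\sum_j|A_j^*k|^2\ge\nu^2|k|^2$ for all
$k\in\bR^d$.
\end{assumption}

This assumption is in force from now on. We also fix
$$
\text{a real number } s>d/2+3\quad\text{and an integer } r>d/2 .
$$
The components of $p=v+\hbar D_x/2$ and $q=v-\hbar D_x/2$ commute with each
other. Let $Z_\hbar f$ be the collection of all $p^\alpha q^\beta f$ with
$|\alpha|,|\beta|\le r$. Denote by $\cH^s_\hbar$ the Hilbert space of real
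functions $f$ for which
$$
\|f\|_{s,\hbar}:=\|Z_\hbar f\|_{H^s(X\times\bR^d)}<\infty .
$$
In particular, $\cH^s_0$ is the usual Sobolev space with weight $\jb v^{2r}$.
Differences of solutions will be measured in the norms
$$
|f|_n^2=\sum_{|\gamma|\le n}\|v^\gamma f\|^2_{L_2}.
$$

Set
$$
B_t=tI+\sum_jA_jW^j_t,\qquad S_tg(x,v)=g(x-B_tv,v).
$$
The operators $S_t$ are unitary in $L_2$ and commute with $p$ and $q$. Hence
$S_t^{\pm1}$ are strongly continuous in $t$, and locally bounded, in
$\cH^s_\hbar$. By the It\^o--Wentzell formula the substitution
$x\to x+B_tv$ turns \eqref{eq} into equation \eqref{mild} below, which we
take as the definition.

\begin{definition}
Let $\tau$ be a stopping time. A {\em solution on\/} $[0,\tau)$ is a process
$f_t$, $t<\tau$, with continuous paths in $\cH^s_\hbar$, such that
$f_tI_{t<\tau}$ is adapted and (a.s.) for all $t<\tau$
\begin{equation}\label{mild}
S_t^{-1}f_t=f_0+\int_0^tS_u^{-1}\Theta_\hbar(\phi_{f_u})f_u\,du .
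\end{equation}
It is {\em maximal\/} if every solution with the same $f_0$ is its
restriction.
\end{definition}

The integrand in \eqref{mild} is continuous in $L_2$ by Corollary
\ref{c-bilin}. Initial data are always $\cF_0$-measurable. For a maximal
solution on $[0,\tau^*)$ we put
$$
\tau(f,L)=\inf\{t<\tau^*:\|f_t\|_{s,\hbar}\ge L\},\qquad
\inf\emptyset=\infty .
$$

Below, the constants $N,c>0$ depend only on $d,r,s,\nu$, the matrices $A_j$,
and the arguments shown in parentheses. They never depend on $\hbar$ or on the
symbol. The first theorem is proved in Section \ref{s6}.

\begin{theorem}\label{t1}
Let $\hbar\in[0,1]$, let $V$ be a symbol, and let $\|f_0\|_{s,\hbar}\le R$
for a constant $R>0$. Then \eqref{eq} has a unique maximal solution. Its
lifetime $\tau^*$ is positive (a.s.), and
$$
\limsup_{t\uparrow\tau^*}\|f_t\|_{s,\hbar}=\infty\quad
\text{(a.s.) on }\{\tau^*<\infty\}.
$$
Moreover, there is a $c=c(R)\in(0,1)$ such that
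\begin{equation}\label{tail}
P\big(\tau(f,4R)\le t\big)\le e^{-c/t},\qquad 0<t\le c,
\end{equation}
and for all $L>R$ and $T<\infty$
\begin{equation}\label{gain}
E\int_0^{T\wedge\tau(f,L)}\|\rho_{f_t}\|^2_{H^{s+1/2}(X)}\,dt\le N(L,T).
\end{equation}
\end{theorem}

The next two theorems are proved in Section \ref{s7}. For symbols $V,\bar V$
denote
$$
\delta(V,\bar V)=\sup_k\jb k^{-2}|V(k)-\bar V(k)| .
$$

\begin{theorem}\label{t2}
Let $f$ and $\bar f$ be the maximal solutions corresponding to $(\hbar,V)$
and $(0,\bar V)$, and let $\|f_0\|_{s,\hbar},\|\bar f_0\|_{s,0}\le R$. Take
$L>R$, $T<\infty$, and set $\tau=T\wedge\tau(f,L)\wedge\tau(\bar f,L)$. Then
$$
E\sup_{t\le\tau}|f_t-\bar f_t|_r^2\le
N(L,T)\big(E|f_0-\bar f_0|_r^2+\hbar^4+\delta^2(V,\bar V)\big).
$$
\end{theorem}

For $\hbar=0$ convergence holds in the top norm and on the whole lifetime of
the limit.

\begin{theorem}\label{t3}
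Let $\hbar=0$. Let $f^n$ and $f$ be maximal solutions with symbols $V_n,V$ and
lifetimes $\tau^*_n,\tau^*$. Assume that
$\|f^n_0\|_{s,0},\|f_0\|_{s,0}\le R$, that $E\|f^n_0-f_0\|^2_{s,0}\to0$, and
that $V_n\to V$ locally uniformly. Then for all $T,\varepsilon>0$
$$
P\Big(T<\tau^*\ \text{and}\ \big[\tau_n^*\le T\ \text{or}\
\sup_{t\le T}\|f^n_t-f_t\|_{s,0}>\varepsilon\big]\Big)\to0 .
$$
\end{theorem}

\begin{remark}
Theorems \ref{t1} and \ref{t3} with $V_n=V\equiv1$ give Hadamard
well-posedness of the Vlasov--Benney equation with noise. The choice
$V(k)=(1+\varepsilon^2|k|^2)^{-1}$, $\bar V\equiv1$ gives the quasineutral
limit with error $O(\varepsilon^2)$. The choice $V=\bar V\equiv\pm1$ gives the
semiclassical limit with error $O(\hbar^2)$. By \eqref{tail} both error bounds
hold on time intervals that do not shrink as $\varepsilon,\hbar\to0$.

The results are local in time. They do not cover the quasineutral limit for
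electrons, in which the symbols are not uniformly bounded.
\end{remark}

\begin{remark}
The instability survives in any lattice direction that the noise misses. Let
$X=\bT^d$, $\hbar=0$, $V\equiv1$, and suppose that $A_j^*k_0=0$ for all $j$
and some $k_0\in\bZ^d\setminus\{0\}$. Take a nonzero even function
$\mu\ge0$ in $C_0^\infty(\{|k_0\cdot v|>1\})$. Then
$$
\int\frac{k_0\cdot\nabla\mu}{k_0\cdot v-i}\,dv
=|k_0|^2\int\frac{(k_0\cdot v)^2-1}{((k_0\cdot v)^2+1)^2}\,\mu\,dv>0,
$$
and we scale $\mu$ to make this number equal to one. For every $n\ge1$ the
function
$$
e^{nt+ink_0\cdot x}\,\frac{k_0\cdot\nabla\mu(v)}{k_0\cdot v-i}
$$
solves the linearization of \eqref{eq} at $\mu$, for every path of the noise.
Hence the linearized equation is ill posed in all Sobolev spaces.
\end{remark}

\section{On the density and the force}\label{s3}

In this section and the next one we treat two cases at once. Either
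$\hbar\in[0,1]$ and $Z=Z_\hbar$, or $\hbar=0$ and $Z$ is the smaller collection
$Z'f=(v^\gamma f)_{|\gamma|\le r}$. We write
$\|f\|_\sigma=\|Zf\|_{H^\sigma}$, and use $\|f\|'_\sigma$ when we want to
specify $Z=Z'$. Thus $\|f\|'_0=|f|_r$. Since $v=(p+q)/2$,
\begin{equation}\label{prime}
\|f\|'_\sigma\le N\|f\|_{\sigma,\hbar}.
\end{equation}
Put
$$
\Phi_f(k)=\jb{\hbar k}^r|\hat\rho_f(k)| .
$$

\begin{lemma}\label{l-trace}
We have
\begin{equation}\label{trace}
\Phi_f^2(k)\le N\int\jb\eta^{-3}|\widehat{Zf}(k,\eta)|^2\,d\eta .
\end{equation}
Consequently, $\|\jb k^\sigma\Phi_f\|_{L_2}\le N\|f\|_\sigma$ for
$\sigma\ge0$, and $\|\jb k^3\Phi_f\|_{L_1}\le N\|f\|_s$.
\end{lemma}

Proof. Let $Z=Z_\hbar$. After the Fourier transform in $x$ alone, $p$ and $q$
become the vectors $v\pm\hbar k/2$. Set
$\psi_\alpha(p)=p^\alpha/\sum_{|\gamma|\le r}p^{2\gamma}$. For $|\alpha|\le r$
this function and its derivatives up to order two are bounded by
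$N\jb p^{-r}$. Also
$$
1=\sum_{|\alpha|,|\beta|\le r}\psi_\alpha(p)\psi_\beta(q)\,p^\alpha q^\beta .
$$
Therefore $\hat\rho_f(k)$ is the sum of the pairings in $v$ of
$p^\alpha q^\beta f$ with $\psi_\alpha(p)\psi_\beta(q)$. Since
$\max(|p|,|q|)\ge\hbar|k|/2$ and $2r>d$,
$$
\|\psi_\alpha(p)\psi_\beta(q)\|^2_{H^2_v}\le
N\int\jb p^{-2r}\jb q^{-2r}\,dv\le N\jb{\hbar k}^{-2r}.
$$
The duality between $H^2_v$ and $H^{-2}_v$ gives \eqref{trace}, even with
$\jb\eta^{-4}$. For $Z=Z'$ use $1=\sum\psi_\alpha(v)v^\alpha$. The remaining
assertions follow because $\jb k\le\Lambda$ and $s-3>d/2$. \qed

\begin{lemma}\label{l-comm}
For any symbol,
$Z\Theta_\hbar(\phi_f)g=\Theta_\hbar(\phi_f)Zg+\cR$, where
\begin{equation}\label{rem}
|\hat\cR(k,\eta)|\le N\int|\ell|\jb{\hbar\ell}^{-1}\Phi_f(\ell)\,
|\widehat{Zg}(k-\ell,\eta)|\,d\ell .
\end{equation}
\end{lemma}

Proof. For $\hbar=0$ this is the Leibniz rule. For $\hbar>0$ write
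$\phi=\phi_f$ and $\phi_\pm=\phi(x\pm\hbar D_v/2)$. A direct computation gives
$$
[p_n,\phi_+]=[q_n,\phi_-]=0,\quad
[q_n,\phi_+]=i\hbar(\partial_n\phi)_+,\quad
[p_n,\phi_-]=-i\hbar(\partial_n\phi)_- .
$$
Hence $[p^\alpha q^\beta,\Theta_\hbar(\phi)]g$ is a linear combination, with
bounded coefficients, of terms
$\hbar^{|\gamma|-1}(\partial^\gamma\phi)_\pm\,p^{\alpha'}q^{\beta'}g$, where
$1\le|\gamma|\le r$, $\alpha'\le\alpha$, $\beta'\le\beta$. On the Fourier side
$(\partial^\gamma\phi)_\pm$ is the convolution in $k$ with
$(i\ell)^\gamma\hat\phi(\ell)e^{\pm i\hbar\ell\cdot\eta/2}$. It remains to
note that $\hbar^{|\gamma|-1}|\ell|^{|\gamma|}\le
|\ell|\jb{\hbar\ell}^{r-1}$. \qed

\medskip
We will repeatedly use two forms of Young's inequality. If $*$ denotes
convolution in $k$, then for $u_1=u_1(k)$ and $u_2=u_2(k,\eta)$
\begin{equation}\label{young}
\|u_1*u_2\|_{L_2}\le\|u_1\|_{L_1}\|u_2\|_{L_2},\quad
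\|u_1*u_2\|_{L_2}\le\|u_1\|_{L_2}\|u_2\|_{L_1(dk;L_2(d\eta))}.
\end{equation}
The Cauchy--Schwarz inequality in $k$ also gives
\begin{equation}\label{mixed}
\|\Lambda^3\widehat{Zg}\|_{L_1(dk;L_2(d\eta))}\le N\|g\|_s .
\end{equation}

\begin{corollary}\label{c-bilin}
We have
\begin{equation}\label{point}
\big|\widehat{Z\Theta_\hbar(\phi_f)g}(k,\eta)\big|\le
N\jb\eta\int|\ell|\Phi_f(\ell)|\widehat{Zg}(k-\ell,\eta)|\,d\ell ,
\end{equation}
and $\|\Theta_\hbar(\phi_f)g\|_0\le N(\sigma)\|f\|_\sigma\|g\|_1$ for
$\sigma>d/2+1$. If $\hbar>0$, then also
\begin{equation}\label{semi}
\|\Theta_\hbar(\phi_f)g\|_s\le N\hbar^{-1}\|f\|_s\|g\|_s .
\end{equation}
\end{corollary}

Indeed, \eqref{point} follows from \eqref{kernel}, \eqref{rem}, and
$|\kappa_\hbar(z)|\le|z|$. It implies the second assertion by \eqref{young}.
For $\hbar>0$ we have $|\kappa_\hbar|\le2/\hbar$ and
$|\ell|\jb{\hbar\ell}^{-1}\le1/\hbar$, so the left-hand side of \eqref{point}
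is at most $N\hbar^{-1}\Phi_f*|\widehat{Zg}|$. To get \eqref{semi}, use
$\Lambda^s(k,\eta)\le N\jb\ell^s+N\Lambda^s(k-\ell,\eta)$, \eqref{young}, and
\eqref{mixed}.

\begin{lemma}\label{l-cons}
For $\hbar\in[0,1]$ and any symbol,
$$
\big|\big(\Theta_\hbar(\phi_f)-\Theta_0(\phi_f)\big)f\big|_r\le
N\hbar^2\|f\|_{s,\hbar}^2 .
$$
\end{lemma}

Proof. The $n$th derivative of $\kappa_\hbar(z)-z$ is bounded by
$\hbar^2|z|^{3-n}$ if $n\le3$, and by $\hbar^{n-1}$ if $n\ge3$. Hence for
$|\gamma|\le r$
$$
\big|\partial_\eta^\gamma\big(\kappa_\hbar(\ell\cdot\eta)-\ell\cdot\eta\big)
\big|\le\hbar^2|\ell|^3\jb\eta^3\jb{\hbar\ell}^r .
$$
Multiplication by $v$ is $i\nabla_\eta$. By \eqref{kernel}, the Leibniz rule,
and \eqref{young}, the norm in question is at most
$N\hbar^2\|\jb\ell^3\Phi_f\|_{L_1}\|f\|'_3$. Now apply Lemma \ref{l-trace}
with $Z=Z_\hbar$, and \eqref{prime}. \qed

\section{On an energy functional}\label{s4}

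A {\em weight\/} is a positive function $w\in C^2[1,\infty)$ such that, for
some constant $K$,
$$
0\le\lambda w'(\lambda)\le Kw(\lambda),\qquad
\lambda^2|w''(\lambda)|\le K^2w(\lambda).
$$
In estimates involving a weight, constants may also depend on $K$. Set
$$
\|f\|_w^2=\iint w^2(\Lambda)|\widehat{Zf}|^2\,dk\,d\eta,\qquad
[f]_w^2=\iint w^2(\Lambda)\frac{\Lambda}{\jb\eta^3}|\widehat{Zf}|^2
\,dk\,d\eta .
$$
For $w\equiv1$ we write $\|f\|_0$ and $[f]_0$. By \eqref{trace},
\begin{equation}\label{half}
\|w(\jb k)\jb k^{1/2}\Phi_f\|_{L_2}\le N[f]_w .
\end{equation}

\begin{lemma}\label{l-weights}
(i) Any weight is the increasing limit of bounded weights with constant $2K$.

(ii) For any relatively compact set $\mathfrak M\subset L_2(\Omega;\cH^s_0)$
there is a weight $w$ such that $\lambda^{-s}w(\lambda)\uparrow\infty$ and,
with $Z=Z_0$, we have $\sup_{g\in\mathfrak M}E\|g\|_w^2<\infty$. For this
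weight and all $\lambda\ge1$
\begin{equation}\label{interp}
\|g\|_s\le\lambda^s\|g\|_0+\lambda^sw^{-1}(\lambda)\|g\|_w .
\end{equation}
\end{lemma}

Proof. For (i) take $w/(1+w/n)$. For (ii), use compactness to choose
$\lambda_n\ge1$ such that $\lambda_{n+1}\ge2\lambda_n$ and the region
$\Lambda\ge\lambda_n$ contributes at most $2^{-n}$ to $E\|g\|_s^2$ for all
$g\in\mathfrak M$. Take a smooth nondecreasing $\zeta$ equal to $0$ on $[0,1]$
and to $1$ on $[2,\infty)$, and put
$w=\lambda^s(1+\sum_n\zeta(\lambda/\lambda_n))$. To get \eqref{interp}, split
the integral at $\Lambda=\lambda$. \qed

\medskip
Given a weight $w$ and a number $M\ge1$, define
$$
a(k,\eta)=w^2(\Lambda)\big(1+e^{-M\jb\eta/\Lambda}\big),\qquad
(g,h)_a=\operatorname{Re}\iint a\,\widehat{Zg}\cdot
\overline{\widehat{Zh}}\,dk\,d\eta .
$$
It is essential that $w^2\le a\le2w^2$ for all $M$. The constants $N$ in this
section are independent of $M$.

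\begin{lemma}\label{l-a}
We have $|\nabla_{k,\eta}a|\le NMw^2/\Lambda$ and
\begin{equation}\label{concave}
\sum_j(A_j^*k\cdot\nabla_\eta)^2a\le
-M\nu^2w^2\frac{\Lambda}{\jb\eta^3}+NM^2w^2 ,
\end{equation}
where $w=w(\Lambda)$.
\end{lemma}

Proof. Let $y=\jb\eta/\Lambda$. The first derivatives of $y$ are bounded by
$N/\Lambda$. The derivatives of $w^2(\Lambda)$ of order $n=1,2$ are bounded by
$Nw^2\Lambda^{-n}$. This gives the first assertion.

Take $\xi\in\bR^d$ and write $\partial=\xi\cdot\nabla_\eta$. Then
$\partial^2y=\Lambda^{-1}\partial^2\jb\eta+O(\Lambda^{-2}|\xi|^2)$ and
$$
\partial^2\jb\eta=\frac{|\xi|^2\jb\eta^2-(\xi\cdot\eta)^2}{\jb\eta^3}
\ge\frac{|\xi|^2}{\jb\eta^3}.
$$
Therefore
$$
\partial^2a\le-Me^{-My}\frac{w^2|\xi|^2}{\Lambda\jb\eta^3}
+NM^2\frac{w^2|\xi|^2}{\Lambda^2}.
$$
Since $e^{-My}\ge1-M\jb\eta/\Lambda$, the factor $e^{-My}$ can be dropped at
the cost of increasing $N$. Now take $\xi=A_j^*k$, sum over $j$, and use
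$$
\nu^2(\Lambda^2-\jb\eta^2)\le\sum_j|A_j^*k|^2\le N\Lambda^2 .
$$
This yields \eqref{concave}. \qed

\begin{lemma}\label{l-ito}
Let $w$ be bounded and let $\tau$ be a bounded stopping time. Let $h_t,H_t$,
$t<\tau$, be progressively measurable processes such that $\|h_0\|_1$,
$\|h_t\|_1$, and $\|H_t\|_0$ are bounded by a nonrandom constant and
$$
S_t^{-1}h_t=h_0+\int_0^tS_u^{-1}H_u\,du .
$$
Define $h_\tau$ by the same formula. Then $\cE_t=(h_t,h_t)_a$ satisfies on
$[0,\tau]$
\begin{equation}\label{ito}
d\cE_t\le\Big(-\frac{M\nu^2}2[h_t]_w^2+NM^2\cE_t+2(H_t,h_t)_a\Big)dt
+\cE_t\sum_j\beta^j_t\,dW^j_t
\end{equation}
with a progressively measurable process $\beta$ such that $|\beta_t|\le NM$.
\end{lemma}

Proof. The process $G_t=S_t^{-1}Zh_t$ is absolutely continuous in $L_2$, with
derivative $S_t^{-1}ZH_t$. Since
$\widehat{S_tg}(k,\eta)=\hat g(k,\eta+B_t^*k)$,
$$
\cE_t=\iint a(k,\eta-B_t^*k)\,|\hat G_t(k,\eta)|^2\,dk\,d\eta .
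$$
If we restrict the integration to $|k|\le n$, this is a $C^2$ function of
$(B_t,G_t)$, and It\^o's formula applies. The terms containing derivatives of
$a$ have integrands bounded by a constant times $\Lambda|\widehat{Zh_t}|^2$.
So we can let $n\to\infty$ and obtain
\begin{align*}
d\cE_t={}&\iint\Big(\frac12\sum_j(A_j^*k\cdot\nabla_\eta)^2a
-k\cdot\nabla_\eta a\Big)|\widehat{Zh_t}|^2\,dk\,d\eta\,dt
+2(H_t,h_t)_a\,dt\\
&-\sum_j\iint(A_j^*k\cdot\nabla_\eta a)\,|\widehat{Zh_t}|^2\,dk\,d\eta\,dW^j_t .
\end{align*}
Now \eqref{ito} follows from Lemma \ref{l-a}. \qed

\medskip
The point of the next lemma is that $M$ does not appear in front of the terms
containing $[\,\cdot\,]_w$.

\begin{lemma}\label{l-tri}
Let $w$ be bounded, let $f,g,h$ be real functions with finite norms
$\|\cdot\|_s$, and let the symbol be arbitrary. Then
\begin{equation}\label{tri1}
|(\Theta_\hbar(\phi_f)h,h)_a|\le NM\|f\|_s\|h\|_w^2+N\|h\|_s[f]_w[h]_w .
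\end{equation}
If $w\equiv1$, then the last term can be omitted, and
\begin{equation}\label{tri2}
|(\Theta_\hbar(\phi_h)g,h)_a|\le N\|g\|_s[h]_0^2 .
\end{equation}
\end{lemma}

Proof. Write $F=|\widehat{Zh}|$, $\Lambda=\Lambda(k,\eta)$,
$\Lambda'=\Lambda(k-\ell,\eta)$, and $b=\sqrt a$. In the variables $(x,\eta)$
the operator $\Theta_\hbar(\phi_f)$ is multiplication by a purely imaginary
function. Hence it is skew-symmetric on $H^1$, and the principal term in Lemma
\ref{l-comm} contributes only through its commutator with the Fourier
multiplier $b$. By \eqref{kernel} and \eqref{rem}, the left-hand side of
\eqref{tri1} is at most
\begin{equation}\label{triple}
N\iiint J\,|\ell|\Phi_f(\ell)\,F(k-\ell,\eta)\,w(\Lambda)F(k,\eta)
\,d\ell\,dk\,d\eta,
\end{equation}
where
$$
J=|b(k,\eta)-b(k-\ell,\eta)|\,|\eta|+w(\Lambda).
$$

Consider first the region $|\ell|\le\Lambda'/2$. On the segment joining
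$(k-\ell,\eta)$ to $(k,\eta)$ the function $\Lambda(\cdot)$ stays between
$\Lambda'/2$ and $3\Lambda'/2$. By Lemma \ref{l-a}, on this segment
$|\nabla b|\le NMw(\Lambda')/\Lambda'$. Since $|\eta|\le\Lambda'$, we get
\begin{equation}\label{Jlow}
J\le NM\jb\ell\,w(\Lambda').
\end{equation}
By \eqref{young} and Lemma \ref{l-trace}, this region contributes to
\eqref{triple} at most
$$
NM\|\jb\ell^2\Phi_f\|_{L_1}\|h\|_w^2\le NM\|f\|_s\|h\|_w^2 .
$$

In the region $|\ell|>\Lambda'/2$ we have $\Lambda,\Lambda'\le3|\ell|$. Since
$b\le\sqrt2\,w$, it follows that $J\le Nw(\jb\ell)\jb\eta$. If $w\equiv1$,
then \eqref{Jlow} holds here too, because $\jb\eta\le2|\ell|$. This proves
\eqref{tri1} without the last term for $w\equiv1$.

For general $w$ we use the inequality $|\ell|\le2\Lambda\jb{k-\ell}$. It
implies, for all $k,\ell,\eta$, that
\begin{equation}\label{split}
|\ell|\jb\eta\le N\jb\ell^{1/2}\cdot(\Lambda')^3\cdot
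\Lambda^{1/2}\jb\eta^{-3/2}.
\end{equation}
By \eqref{young}, \eqref{half}, and \eqref{mixed}, the second region
contributes at most
$$
N\|w(\jb\ell)\jb\ell^{1/2}\Phi_f\|_{L_2}\,
\|\Lambda^3F\|_{L_1(dk;L_2(d\eta))}\,[h]_w\le N[f]_w\|h\|_s[h]_w .
$$
This proves \eqref{tri1}.

Finally, by \eqref{point} the left-hand side of \eqref{tri2} is at most
$$
N\iiint|\ell|\jb\eta\,\Phi_h(\ell)\,|\widehat{Zg}(k-\ell,\eta)|\,F(k,\eta)
\,d\ell\,dk\,d\eta .
$$
We estimate this integral by \eqref{split} in the same way. \qed

\section{A priori estimates}\label{s5}

\begin{lemma}\label{l-one}
Let $\hbar\in[0,1]$ and $Z=Z_\hbar$. Let $f$ be a solution on $[0,\tau)$,
where $0<\tau\le T$, and suppose that $\|f_t\|_s\le L$ for $t<\tau$. Then for
any weight $w$
\begin{equation}\label{one}
E\sup_{t<\tau}\|f_t\|_w^2+E\int_0^\tau[f_t]_w^2\,dt\le
N(L,T)\,E\|f_0\|_w^2 .
\end{equation}
Furthermore, there is a $c=c(L)\in(0,1)$ such that for $0<t\le c$
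\begin{equation}\label{onetail}
P\Big(\sup_{u<\tau\wedge t}\|f_u\|_w>3\|f_0\|_w\Big)\le e^{-c/t}.
\end{equation}
\end{lemma}

Proof. By Lemma \ref{l-weights}\,(i) and monotone convergence we may assume
that $w$ is bounded. By Corollary \ref{c-bilin}, Lemma \ref{l-ito} applies
with $h=f$ and $H=\Theta_\hbar(\phi_f)f$. By \eqref{tri1},
$$
2(H_t,f_t)_a\le NML\,\cE_t+N_0L[f_t]_w^2 ,
$$
where $N_0$ does not depend on $M$. Choose $M=1+4N_0L/\nu^2$. Then on
$[0,\tau]$
\begin{equation}\label{closed}
d\cE_t+\frac{\nu^2}4[f_t]_w^2\,dt\le\Gamma\cE_t\,dt+\cE_t\,dm_t ,
\end{equation}
where $\Gamma=\Gamma(L)\ge1$, and $m$ is a continuous martingale with $m_0=0$
whose quadratic variation satisfies $d\langle m\rangle_t\le\Gamma\,dt$.

The process $\cE_t$ is bounded, so we can take expectations. Gronwall's
inequality bounds $E\cE_{t\wedge\tau}$, $t\le T$, and
$E\int_0^\tau[f_t]_w^2\,dt$ by $N(L,T)E\cE_0$. By the Burkholder--Davis--Gundy
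inequality,
$$
E\sup_{t\le\tau}\Big|\int_0^t\cE_u\,dm_u\Big|\le
\frac12E\sup_{t\le\tau}\cE_t+N\Gamma E\int_0^\tau\cE_t\,dt .
$$
Together with \eqref{closed} this proves \eqref{one}.

By \eqref{closed} and It\^o's formula, the process
$\cE_t\exp(-\Gamma t-m_t+\langle m\rangle_t/2)$ is nonincreasing. Hence
$\|f_u\|_w^2\le2\|f_0\|_w^2\exp(\Gamma u+m_u)$ for $u<\tau$. Take
$c=1/(2\Gamma)$ and $t\le c$. Since $2e^{3/2}<9$, the event in
\eqref{onetail} implies $\sup_{u\le t\wedge\tau}m_u>1$. By the exponential
martingale inequality the latter has probability at most
$e^{-1/(2\Gamma t)}$. \qed

\begin{lemma}\label{l-two}
For $i=1,2$ let $f^i$ be a solution on $[0,\tau)$ corresponding to
$(\hbar_i,V_i)$, where $0<\tau\le T$. Suppose that
$\|f^i_t\|_{s,\hbar_i}\le L$ for $t<\tau$. Then
$$
E\sup_{t<\tau}|f^1_t-f^2_t|_r^2\le N(L,T)\big(E|f^1_0-f^2_0|_r^2
+\hbar_1^4+\hbar_2^4+\delta^2(V_1,V_2)\big).
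$$
If $\hbar_1=\hbar_2=0$, the same holds with $|\cdot|_{2r}$ in place of
$|\cdot|_r$.
\end{lemma}

Proof. We use Section \ref{s4} with $\hbar=0$ and $w\equiv1$. We take $Z=Z'$
for the first assertion and $Z=Z_0$ for the second. In either case
$\|f^i_t\|_s\le NL$, by \eqref{prime}. Write $\rho^i=\rho_{f^i}$ and
$\phi^i=V_i(D)\rho^i$. The difference $h=f^1-f^2$ satisfies the equation of
Lemma \ref{l-ito} with
$$
H=\Theta_0(\phi^1)h+\Theta_0\big(V_1(D)\rho_h\big)f^2+e,
$$
where
\begin{align*}
e={}&\big(\Theta_{\hbar_1}(\phi^1)-\Theta_0(\phi^1)\big)f^1
-\big(\Theta_{\hbar_2}(\phi^2)-\Theta_0(\phi^2)\big)f^2\\
&+\Theta_0\big((V_1-V_2)(D)\rho^2\big)f^2 .
\end{align*}
Let $\delta=\delta(V_1,V_2)$. The proof of \eqref{point}, together with
\eqref{young}, bounds the norm $\|\cdot\|_0$ of the last term by
$$
N\delta\,\|\jb\ell^3\hat\rho^2\|_{L_1}\|f^2\|_1\le N\delta L^2 .
$$
The first two terms of $e$ are estimated in Lemma \ref{l-cons}, and they vanish
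if $\hbar_1=\hbar_2=0$. Thus
$\|e_t\|_0\le NL^2(\hbar_1^2+\hbar_2^2+\delta)$.

By Lemma \ref{l-tri} with $w\equiv1$,
$$
2(H_t,h_t)_a\le NML\,\cE_t+N_0L[h_t]_0^2+\cE_t+N\|e_t\|_0^2 ,
$$
where $N_0$ does not depend on $M$. Choosing $M$ as in the previous proof, we
get
$$
d\cE_t\le(\Gamma\cE_t+N\|e_t\|_0^2)\,dt+\cE_t\,dm_t .
$$
The inequalities of Gronwall and Burkholder--Davis--Gundy finish the proof as
before. \qed

\section{Proof of Theorem \protect\ref{t1}}\label{s6}

Suppose that the maximal solution exists and has the stated behavior at
$\tau^*$. Then $\tau(f,L)\le\tau^*$, and Lemma \ref{l-one} with
$w=\lambda^s$ gives the two remaining assertions. Namely, \eqref{tail} follows
from \eqref{onetail} with $L=4R$, and \eqref{gain} follows from \eqref{one}
and \eqref{half}. We therefore concentrate on existence, uniqueness, and the
behavior at $\tau^*$.

\smallskip
{\em Step 1. The case $\hbar>0$.} By \eqref{semi}, for each path of the noise
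\eqref{mild} is an ordinary differential equation for $S_t^{-1}f_t$ in
$\cH^s_\hbar$. Its right-hand side is continuous and, locally uniformly in
$t$, bounded and Lipschitz on bounded sets. Hence there is a unique maximal
solution, and its norm is unbounded if the lifetime is finite. The right-hand
side at time $t$ depends on the noise only through $B_t$. Therefore the
lifetime is a stopping time and the solution is adapted. This proves the
theorem for $\hbar>0$.

In the remaining steps $\hbar=0$. We obtain the solution as a semiclassical
limit.

\smallskip
{\em Step 2. Approximations.} Apply Lemma \ref{l-weights}\,(ii) to
$\mathfrak M=\{f_0\}$ and fix the resulting weight $w$. We write
$\|\cdot\|_{w,\hbar}$ for the corresponding norm with $Z=Z_\hbar$. Put
$\hbar_n=2^{-n}$, and let $f^n_0$ be the part of $f_0$ with frequencies
$|k|\le2^n$. Expanding $p^\alpha q^\beta$, we see that pointwise
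$$
|\widehat{Z_{\hbar_n}f^n_0}|\le N_1|\widehat{Z_0f_0}| .
$$
Hence $\|f^n_0\|_{s,\hbar_n}\le N_1R$ and
$\sup_nE\|f^n_0\|^2_{w,\hbar_n}<\infty$. Also
$|f^n_0-f_0|_r\le NR\hbar_n^2$, since $s>2$.

Let $f^n$ be the maximal solution corresponding to $(\hbar_n,V)$ with initial
value $f^n_0$, and let $\tau_n=1\wedge\tau(f^n,4N_1R)$. Consider the adapted
nondecreasing processes
$$
Y_m(t)=\sup_{u\le t\wedge\tau_m}\|f^m_u\|_{w,\hbar_m}
+\sum_{n<m}2^n\sup_{u\le t\wedge\tau_n\wedge\tau_m}|f^n_u-f^m_u|_r .
$$
By Lemma \ref{l-two}, the $n$th term of the sum has expectation at most
$N(R)2^{-n}$. With Lemma \ref{l-one} this shows that
$C:=\sup_mEY_m(1)<\infty$.

For integers $L\ge1$ define the stopping times
$$
\sigma^L_m=\tau_m\wedge\inf\{t:Y_m(t)>L\},\qquad
\tau=\sup_L\limsup_{m\to\infty}\sigma^L_m .
$$
By \eqref{tail} for $f^m$ and Chebyshev's inequality, for $t\le c=c(N_1R)$
$$
P(\tau\ge t)\ge\limsup_{m\to\infty}P(\sigma^L_m>t)\ge1-e^{-c/t}-C/L .
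$$
Letting $L\to\infty$ and then $t\to0$, we find that $\tau>0$ (a.s.).

\smallskip
{\em Step 3. Passage to the limit.} Fix $\omega$ and $t<\tau(\omega)$. For
some $L$ the set $I=\{m:\sigma^L_m>t\}$ is infinite. For $n<m$ in $I$ the
definition of $Y_m$ gives
$$
\sup_{u\le t}|f^n_u-f^m_u|_r\le L2^{-n}.
$$
Thus along $I$ the functions $f^m$ converge in $|\cdot|_r$, uniformly on
$[0,t]$, to a function $f$. The same inequality, with the larger of the two
constants $L$, compares the sequences obtained from two different choices of
$(t,L)$. So $f$ is well defined on $[0,\tau)$. For fixed $t$ we can take the
least admissible $L$, which makes $L$ and $I$ measurable with respect to
$\cF_t$. Hence $f_tI_{t<\tau}$ is adapted.

By \eqref{prime} and interpolation, the convergence also holds in
$\|\cdot\|'_\sigma$ for $\sigma<s$. By Lemma \ref{l-cons} and Corollary
\ref{c-bilin}, the terms $\Theta_{\hbar_m}(\phi_{f^m})f^m$ converge to
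$\Theta_0(\phi_f)f$ in $|\cdot|_r$, uniformly on $[0,t]$. Therefore $f$
satisfies \eqref{mild} with $\hbar=0$.

Next, $Z_{\hbar_m}f^m_u\to Z_0f_u$ in the sense of distributions. By lower
semicontinuity of the norms,
$$
\|f_u\|_{s,0}\le4N_1R,\qquad\|f_u\|_{w,0}\le L,\qquad u\le t .
$$
The first bound and Corollary \ref{c-bilin} with $Z=Z_0$ show that the
integrand in \eqref{mild} is bounded in $|\cdot|_{2r}$. Hence $f$ is continuous
in this norm. The second bound and \eqref{interp} then show that $f$ is
continuous in $\cH^s_0$. Thus $f$ is a solution on $[0,\tau)$.

\smallskip
{\em Step 4. The maximal solution.} Take two solutions with the same initial
value, and stop them at time $L$ or when one of their norms reaches $L$,
whichever comes first. By Lemma \ref{l-two} they coincide up to that time.
Since $L>R$ is arbitrary, they coincide wherever both are defined. So the
family of stopping times $\tau$ for which there is a solution on $[0,\tau)$ is
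closed under taking maxima. Its essential supremum $\tau^*$ is then the limit
of an increasing sequence from the family. Pasting the corresponding solutions
together, we obtain the maximal solution.

Take $L>R$ and set $\tau'=L\wedge\tau^*\wedge\tau(f,L)$. By \eqref{one},
$\sup_{t<\tau'}\|f_t\|_{w,0}<\infty$ (a.s.). As at the end of Step 3, it
follows that $f_t$ has a limit $f_{\tau'}$ in $\cH^s_0$ as $t\uparrow\tau'$.
This limit is $\cF_{\tau'}$-measurable and its norm is at most $L$. Apply
Steps 2 and 3 with initial value $f_{\tau'}$, filtration $\cF_{\tau'+t}$, and
Wiener processes $W^j_{\tau'+t}-W^j_{\tau'}$. The operator
$S_{\tau'+t}S_{\tau'}^{-1}$ is the shear with matrix
$B_{\tau'+t}-B_{\tau'}$, so the new solution extends $f$ beyond $\tau'$. Hence
$\tau'<\tau^*$ (a.s.). On $\{\tau^*\le L\}$ this means that the norm of $f$
reaches $L$ before $\tau^*$. Since $L$ is arbitrarily large, the theorem is
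proved.

\section{Proofs of Theorems \protect\ref{t2} and \protect\ref{t3}}\label{s7}

By Theorem \ref{t1}, the stopping time $\tau$ in Theorem \ref{t2} is positive
and strictly less than both lifetimes. Therefore Theorem \ref{t2} is a
particular case of Lemma \ref{l-two}.

To prove Theorem \ref{t3} we use the norms with $Z=Z_0$. The set
$\{f_0,f^1_0,f^2_0,\dots\}$ is compact in $L_2(\Omega;\cH^s_0)$. Let $w$ be
the weight given for this set by Lemma \ref{l-weights}\,(ii). Fix $L>R$ and
put
$$
\tau=T\wedge\tau(f,L),\qquad\tau_n=\tau\wedge\tau(f^n,L+1).
$$
By Theorem \ref{t1} we have $\tau_n<\tau^*\wedge\tau^*_n$.

The symbols are uniformly bounded and converge locally uniformly, so
$\delta(V_n,V)\to0$. The second assertion of Lemma \ref{l-two} and Lemma
\ref{l-one} give
$$
E\sup_{t\le\tau_n}\|f^n_t-f_t\|_0^2\to0,\qquad
\sup_nE\sup_{t\le\tau_n}\|f^n_t-f_t\|_w^2<\infty .
$$
We apply \eqref{interp} and let first $n\to\infty$ and then
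$\lambda\to\infty$. This yields
\begin{equation}\label{top}
E\sup_{t\le\tau_n}\|f^n_t-f_t\|_s^2\to0 .
\end{equation}
On the event $\{\tau_n<\tau\}$ we have
$\|f^n_{\tau_n}-f_{\tau_n}\|_s\ge1$. Hence \eqref{top} implies that
$P(\tau_n<\tau)\to0$.

On the event $\{T<\tau(f,L),\ \tau_n=\tau\}$ we have $\tau_n=T<\tau_n^*$.
Consequently, by \eqref{top}, the upper limit of the probabilities in Theorem
\ref{t3} is at most
$$
P\big(\tau(f,L)\le T<\tau^*\big).
$$
If $T<\tau^*$, then $\|f_t\|_s$ is bounded on $[0,T]$. So the last probability
tends to zero as $L\to\infty$, and Theorem \ref{t3} is proved.

\begin{thebibliography}{99}

\bibitem{AL} D. Ars\'enio and N. Lerner,
{\em An energy method for averaging lemmas}, arXiv:2006.16058.

\bibitem{Ba} A. Baradat,
{\em Nonlinear instability in Vlasov type equations around rough velocity
profiles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020), 489--547.

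\bibitem{BB} C. Bardos and N. Besse,
{\em The Cauchy problem for the Vlasov--Dirac--Benney equation and related
issues in fluid mechanics and semi-classical limits},
Kinet. Relat. Models 6 (2013), 893--917.

\bibitem{BN} C. Bardos and A. Nouri,
{\em A Vlasov equation with Dirac potential used in fusion plasmas},
J. Math. Phys. 53 (2012), 115621.

\bibitem{BL} E. Bernardi and A. Lanconelli,
{\em Regularization by noise for Gevrey well-posedness of a weakly hyperbolic
operator}, arXiv:2603.05050.

\bibitem{BD} A. de Bouard and A. Debussche,
{\em The nonlinear Schr\"odinger equation with white noise dispersion},
J. Funct. Anal. 259 (2010), 1300--1321.

\bibitem{Ch} T. Chaub,
{\em Local well-posedness for a class of singular Vlasov equations},
Kinet. Relat. Models 16 (2023), 187--206.

\bibitem{CG} K. Chouk and M. Gubinelli,
{\em Nonlinear PDEs with modulated dispersion I: nonlinear Schr\"odinger
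equations}, Comm. Partial Differential Equations 40 (2015), 2047--2081.

\bibitem{Do} S. Doi,
{\em On the Cauchy problem for Schr\"odinger type equations and the regularity
of solutions}, J. Math. Kyoto Univ. 34 (1994), 319--328.

\bibitem{FGP} F. Flandoli, M. Gubinelli, and E. Priola,
{\em Well-posedness of the transport equation by stochastic perturbation},
Invent. Math. 180 (2010), 1--53.

\bibitem{GZ} N. Glatt-Holtz and M. Ziane,
{\em Strong pathwise solutions of the stochastic Navier--Stokes system},
Adv. Differential Equations 14 (2009), 567--600.

\bibitem{HH} D. Han-Kwan and M. Hauray,
{\em Stability issues in the quasineutral limit of the one-dimensional
Vlasov--Poisson equation}, Comm. Math. Phys. 334 (2015), 1101--1152.

\bibitem{HN} D. Han-Kwan and T. T. Nguyen,
{\em Ill-posedness of the hydrostatic Euler and singular Vlasov equations},
Arch. Ration. Mech. Anal. 221 (2016), 1317--1344.

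\bibitem{HR16} D. Han-Kwan and F. Rousset,
{\em Quasineutral limit for Vlasov--Poisson with Penrose stable data},
Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 1445--1495.

\bibitem{HR25} D. Han-Kwan and F. Rousset,
{\em Semiclassical limit of cubic nonlinear Schr\"odinger equations for mixed
states}, arXiv:2510.21313.

\bibitem{JLT} P.-E. Jabin, H.-Y. Lin, and E. Tadmor,
{\em Commutator method for averaging lemmas},
Anal. PDE 15 (2022), 1561--1584.

\bibitem{JN} P.-E. Jabin and A. Nouri,
{\em Analytic solutions to a strongly nonlinear Vlasov equation},
C. R. Math. Acad. Sci. Paris 349 (2011), 541--546.

\bibitem{KT} H. Koch and N. Tzvetkov,
{\em On the local well-posedness of the Benjamin--Ono equation in
$H^s(\bR)$}, Int. Math. Res. Not. 2003, no. 26, 1449--1464.

\bibitem{Kr} N. V. Krylov,
{\em H\"ormander's theorem for stochastic partial differential equations},
St. Petersburg Math. J. 27 (2016), 461--479.

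\bibitem{LPS} P.-L. Lions, B. Perthame, and P. E. Souganidis,
{\em Stochastic averaging lemmas for kinetic equations}, arXiv:1204.0317.

\bibitem{We} A. D. Wentzell,
{\em On the equations of the theory of conditional Markov processes},
Theory Probab. Appl. 10 (1965), 357--361.

\end{thebibliography}

\end{document}
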